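\documentclass[reqno,12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{THEalpha}{Theorem}
\renewcommand{\theTHEalpha}{\Alph{THEalpha}}
\newtheorem{PROalpha}[THEalpha]{Proposition}
\newtheorem{CORalpha}[THEalpha]{Corollary}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
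\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\diag}{diag}

\title[Simultaneous linearization on primitive spaces]{On simultaneous linearization of random perturbations of isometries of primitive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a maximal compact connected group of diffeomorphisms acting transitively on a closed manifold $M$. Let $f_1,\dots,f_m$ be $C^\infty$ diffeomorphisms close to elements of $G$ that generate a dense subgroup. Suppose that the action of $G$ is primitive. By a KAM scheme we show that either the $f_i$ are simultaneously $C^\infty$-conjugate to elements of $G$, or their random compositions have a negative Lyapunov exponent for every ergodic stationary measure. Dolgopyat--Krikorian and DeWitt proved this for symmetric spaces of rank one. Examples show that primitivity is necessary when $M$ is simply connected. We also obtain stable ergodicity on irreducible compact symmetric spaces of every rank.
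\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the simultaneous linearization of diffeomorphisms that are close to isometries but need not commute. We first describe the model. Let $G$ be a compact connected Lie group acting effectively and transitively on a closed manifold $M=G/K$ of dimension $d$. Let $R_1,\dots,R_m\in G$ generate a dense subgroup. Typical examples are rotations of a sphere, unitary maps of a Grassmannian, and two-sided translations of a compact simple group.

Consider $C^\infty$ diffeomorphisms $f_1,\dots,f_m$ close to $R_1,\dots,R_m$. We fix positive weights $p_i$ with sum $1$ and compose independently chosen maps, taking $f_i$ with probability $p_i$. A probability measure $\mu$ is \emph{stationary} if $\sum p_i(f_i)_*\mu=\mu$. Each ergodic stationary measure has Lyapunov exponents
\[\lambda_1(\mu)\geq\dots\geq\lambda_d(\mu).\]
They all vanish if the $f_i$ are simultaneously smoothly conjugate to elements of $G$. We are interested in the converse.

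Let us recall some earlier work. Moser \cite{Mos} linearized commuting circle maps near simultaneously Diophantine rotations, and Fayad and Khanin \cite{FK} proved the global version. Commuting maps with parabolic behavior were treated on the cylinder by Chen, Damjanovi\'c and Petkovi\'c \cite{CDP}, and on tori by Damjanovi\'c, Fayad and Saprykina \cite{DFS}.

Dolgopyat and Krikorian \cite{DK} discovered that on the spheres $S^d$, $d\geq2$, the vanishing of the Lyapunov exponents can take the place of commutativity. They deduced stable ergodicity on spheres of even dimension. DeWitt \cite{DeW} extended the linearization theorem to all compact symmetric spaces of rank one and dimension at least two. The circle was studied by Malicet \cite{Mal}.

The proofs in \cite{DK,DeW} use that $G$ is transitive on tangent directions. This determines, to leading order, how a random tangent vector is distributed. Such transitivity holds only in rank one, which leaves the following problem.

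\smallskip
\noindent\textbf{Question.} \textit{On which homogeneous spaces does the vanishing of the Lyapunov exponents force $f_1,\dots,f_m$ to be simultaneously linearizable?}
\smallskip

We know of no earlier answer beyond rank one, even for the Grassmannian of planes in $\mathbb C^4$ or for the group $\mathrm{SU}(3)$. We show that, among simply connected spaces, the answer is: exactly on the primitive ones.

\subsection{Statement of results}
Denote by $\fg$ and $\fk$ the Lie algebras of $G$ and $K$, and by $K^\circ$ the identity component of $K$. We regard $\fg$ as an algebra of vector fields on $M$ and on its finite cover $G/K^\circ$.

\begin{defn}
The space $M=G/K$ is \emph{primitive} if $d\geq2$ and $\fk$ is a maximal proper subalgebra of $\fg$. The group $G$ is \emph{maximal} if, for every $G$-invariant Riemannian metric on $G/K^\circ$, all Killing fields belong to $\fg$.
\end{defn}

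Primitivity means that $G/K^\circ$ has no nontrivial invariant foliation. Maximality means that no larger compact connected group of diffeomorphisms of $G/K^\circ$ contains $G$.

\begin{THEalpha}\label{A}
Let $M=G/K$ be primitive and let $G$ be maximal. There is an integer $k_0=k_0(G,K)$ with the following property. For any $R_1,\dots,R_m\in G$ generating a dense subgroup and any positive weights $p_i$, there is $\vep_0>0$ such that, if $f_1,\dots,f_m$ are $C^\infty$ diffeomorphisms with
\[\dist_{C^{k_0}}(f_i,R_i)<\vep_0,\qquad i=1,\dots,m,\]
then exactly one of the following holds.
\begin{enumerate}
\item[(i)] There is a $C^\infty$ diffeomorphism $H$ with $H^{-1}\circ f_i\circ H\in G$ for all $i$.
\item[(ii)] There is $\chi>0$ with $\lambda_d(\mu)\leq-\chi$ for every ergodic stationary measure $\mu$.
\end{enumerate}
\end{THEalpha}

\begin{Rem}
The $f_i$ need not preserve a volume. If they do, the exponents add up to zero, and (ii) also gives $\lambda_1(\mu)\geq\chi/(d-1)$.
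\end{Rem}

\begin{Rem}
The hypotheses hold for every irreducible symmetric space of compact type, with $G$ the identity component of its isometry group \cite[Ch.~V, Theorem 4.1]{Hel}. More generally, $M$ is primitive whenever $d\geq 2$ and $K^\circ$ acts irreducibly on the tangent space; see \cite{Wol} for these spaces. Primitive spaces may also have reducible isotropy. An example is $\mathrm{Sp}(n)/\mathrm{SU}(2)$, $n\geq3$, with $\mathrm{SU}(2)$ embedded irreducibly \cite{Dyn}. The transitive compact groups that fail to be maximal are studied in \cite{Oni}.
\end{Rem}

The dichotomy fails without primitivity.

\begin{PROalpha}\label{B}
Let $M=G/K$ be simply connected and not primitive, with $d\geq2$. Every tuple in $G$ can be $C^\infty$-approximated by tuples $(f_1,\dots,f_m)$ of volume preserving diffeomorphisms with the following properties. The derivatives of words of length $n$ in the $f_i^{\pm1}$ are $O(n)$, so all Lyapunov exponents vanish. The map $f_1$ is not topologically conjugate to an isometry of any Riemannian manifold.
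\end{PROalpha}

Together these results answer the question above.

\begin{CORalpha}
Let $M=G/K$ be simply connected, with $d\geq 2$ and $G$ maximal. The dichotomy of Theorem \ref{A} holds if and only if $M$ is primitive. For a simply connected compact symmetric space and its connected isometry group, it holds if and only if the space is irreducible.
\end{CORalpha}

The same scheme gives stable ergodicity when the isotropy is irreducible.

\begin{THEalpha}\label{D}
Suppose that $d\geq2$, that $K^\circ$ acts irreducibly on the tangent space, and that $G$ is maximal. There is $k_1=k_1(G,K)$ with the following property. If $R_1,\dots,R_m\in G$ generate a dense subgroup, then any volume preserving $C^\infty$ diffeomorphisms $f_1,\dots,f_m$ that are sufficiently $C^{k_1}$-close to them generate an ergodic action.
\end{THEalpha}

We do not know whether Theorem \ref{D} extends to all primitive spaces. Nor do we describe the perturbations with zero exponents on the other spaces.

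\subsection{Remarks on our assumptions and method}
Each assumption of Theorem \ref{A} has its own role.

$\bullet$ Density of the generated subgroup is the small divisor condition. No arithmetic hypothesis is needed, because $G$ turns out to be semisimple.

$\bullet$ Primitivity excludes the skew products of Proposition \ref{B}. In the proof it makes every nonzero invariant distribution bracket generating.

$\bullet$ Maximality excludes perturbations inside a larger compact group, which also have zero exponents. It corresponds to the assumption in \cite{DK,DeW} that the $R_i$ generate a dense subgroup of the full connected isometry group.

Our plan resembles that of \cite{CDP}. There, only one linearized conjugacy equation is solved, and hypotheses that are invariant under conjugacy force the remaining terms to be of higher order. Here we solve only the average of the $m$ equations. The remaining terms are vector fields $Z_1,\dots,Z_m$, and the invariant hypothesis concerns $\lambda_d$. This use of Lyapunov exponents inside a KAM scheme is due to \cite{DK}.

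The new part is the proof that, for a perturbation of size $\eta$, the $Z_i$ are within $\eta^{1+c}$ of $\fg$. It has three steps.

First, to order $\eta^2$ the random derivative behaves like a diffusion on $\mathrm{GL}(d)$, which we compute. We cannot identify its stationary measures. Instead we choose an invariant metric adapted to the perturbation, by the norm minimization of Kempf and Ness \cite{KN}. In this metric the logarithmic growth of every flag is almost nonnegative. Small exponents then force the $Z_i$ to almost preserve an invariant sub-Riemannian structure, up to a conformal factor. This is a quantitative relative of Baxendale's criterion \cite{Bax} for stochastic flows.

Second, the conformal factor is controlled by the divergence. The reason is the one behind Popp's volume \cite{Mon}: a bracket generating metric determines a volume.

Third, a field that almost preserves the sub-Riemannian structure and the volume almost commutes with a hypoelliptic operator. Hence it is almost a Killing field of a Riemannian metric built from eigenfunctions.

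For Theorem \ref{D} we run the first step on Sobolev norms of small negative order. The idea of turning expansion on average into such a Sobolev estimate is due to DeWitt and Dolgopyat \cite{DD}, who apply it in particular near isometries of rank one spaces.

\subsection{Structure of this paper}
Section \ref{s2} proves Proposition \ref{B}, and Section \ref{s3} collects standard tools. In Section \ref{s4} we solve the averaged equation and reduce Theorems \ref{A} and \ref{D} to three statements. Sections \ref{s5} and \ref{s6} show that the $Z_i$ are of higher order modulo $\fg$. Section \ref{s7} contains the inductive lemma and the KAM iteration. Section \ref{s8} proves ergodicity.

\section{An example of non-linearizable diffeomorphisms with zero exponents}\label{s2}

Throughout the paper we fix a bi-invariant metric on $G$. We give $M$ the quotient metric $g_0$, and normalize the volumes of $G$ and $M$ to be $1$.

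\begin{proof}[Proof of Proposition \ref{B}]
As $M$ is simply connected, $K$ is connected. Choose a subalgebra $\fk\subsetneq\fl\subsetneq\fg$, and let $L$ be the closure of the corresponding connected subgroup. If $L=G$, then $\fl\supset[\fg,\fg]$. But $\fg=\fk+[\fg,\fg]$, since $M$ does not fiber over a torus of positive dimension. Hence $L\neq G$. We get a Riemannian submersion $\pi:M\to B=G/L$ whose base and fibers have positive dimension.

Elements of prime order are dense in $G$. So are the elements that act nontrivially on $B$, and these form an open set. Choose $R_1'$ close to $R_1$ with both properties, and let $q$ be its order. Some point $b_0\in B$ has an orbit of $q$ points. Take a small ball $O$ around $b_0$ whose $q$ images are disjoint and do not have dense union.

A local section of $G\to B$ identifies $\pi^{-1}(O)$ with $O\times L/K$. Choose $\zeta\in\fl\setminus\fk$ and a bump function $\beta$ supported in $O$ with $\beta(b_0)=1$. For small $t>0$ set
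\[h(b,y)=\big(b,\exp(t\beta(b)\zeta)\,y\big),\]
and extend $h$ by the identity. Put $f_1=R_1'\circ h$ and $f_i=R_i$ for $i\geq2$.

Each $f_i$ covers an isometry of $B$ and maps fibers to fibers isometrically. Its derivative is therefore block triangular with orthogonal diagonal blocks. So $f_i$ preserves the volume, and derivatives of words grow at most linearly.

The map $f_1^q$ equals $h\neq\mathrm{id}$ on $\pi^{-1}(O)$, and it is the identity on a nonempty open set. An isometry of a connected manifold that fixes an open set pointwise is the identity. Thus $f_1$ is not conjugate to an isometry.
\end{proof}

\section{Preliminaries}\label{s3}

From now on $M$ is primitive and $G$ is maximal. Let $o=eK$ and $\fm=\fk^\perp\cong T_oM$. We write $\|\cdot\|_r$ for the $C^r$ norm, taking the maximum over $i$ for tuples. For a function or tensor $\psi$ on a $G$-manifold, its average is
\[[\psi]=\int_G\gamma^*\psi\,d\gamma.\]
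Constants $C$ may depend on $G$, $K$, the initial tuple, the weights and the orders of the norms involved. Exponents never depend on the tuple or the weights.

\begin{Lem}\label{prim}
There is no nonzero invariant vector field on $G/K^\circ$, and $G$ is semisimple. Every nonzero invariant distribution on $G/K^\circ$ generates the tangent bundle by brackets of length at most $d$.
\end{Lem}
\begin{proof}
A nonzero $K^\circ$-fixed vector $v\in\fm$ would give a subalgebra $\fk\oplus\RR v$, forcing $d=1$. The center of $\fg$ consists of invariant fields, so it is zero. The successive derived distributions of an invariant distribution are invariant. Within $d$ steps they stabilize at an involutive one, which corresponds to a subalgebra strictly containing $\fk$.
\end{proof}

We use the following standard facts.

\subsection*{Smoothing and interpolation}
There are linear operators $\mathrm S_N$, $N\geq1$, on vector fields such that for integers $r\geq s\geq0$,
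\begin{equation}\label{smooth}
\|\mathrm S_NW\|_r\leq CN^{r-s}\|W\|_s,\qquad \|W-\mathrm S_NW\|_s\leq CN^{s-r}\|W\|_r.
\end{equation}
For tensors we have the Hadamard and Gagliardo--Nirenberg inequalities
\begin{equation}\label{interp}
\|\psi\|_s\leq C\|\psi\|_0^{1-s/r}\|\psi\|_r^{s/r},\qquad
\|\psi\|_r\leq C\|\psi\|_{L^2}^{\theta}\|\psi\|_{r+1}^{1-\theta},\quad\theta=\tfrac2{2r+2+d}.
\end{equation}

\subsection*{Composition}
A diffeomorphism that is $C^1$-close to the identity has the form $e(Y):x\mapsto\exp_xY(x)$ for a $C^1$-small vector field $Y$. For $\gamma\in G$ we have $\gamma^{-1}e(Y)\gamma=e(\gamma^*Y)$. For small $\xi\in\fg$ we have $\exp\xi=e(\xi+O(|\xi|^2))$ in every $C^r$ norm. If $Y$ and $Y'$ are $C^1$-small, then $e(Y)^{\pm1}\circ e(Y')=e(Y'')$ with
\begin{equation}\label{comp}
\|Y''\|_r\leq C(\|Y\|_r+\|Y'\|_r),\qquad \|Y''\mp Y-Y'\|_r\leq C(\|Y\|_{r+1}+\|Y'\|_{r+1})^2.
\end{equation}
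See \cite{Ham} for these tame estimates.

\subsection*{Semialgebraic functions}
A finite semialgebraic function of $\delta\in(0,1)$ is bounded by a power of $1/\delta$ near $0$. If $F_1,F_2\geq0$ are continuous semialgebraic functions on a compact semialgebraic set, and $F_2$ vanishes wherever $F_1$ does, then $F_2\leq CF_1^c$ for some $c>0$. The latter is the \L ojasiewicz inequality. See \cite[\S2.6]{BCR}.

\subsection*{Korn's inequality}
On $G/K^\circ$, uniformly for $g$ in a compact set of invariant Riemannian metrics,
\begin{equation}\label{korn}
\dist_{L^2}(V,\fg)\leq C\|L_Vg\|_{L^2}.
\end{equation}
Indeed, the usual inequality reads $\|V\|_{H^1}\leq C(\|L_Vg\|_{L^2}+\|V\|_{L^2})$. If \eqref{korn} failed, Rellich's theorem would give a nonzero Killing field of a limit metric orthogonal to $\fg$. This contradicts maximality.

\section{Linearized conjugacy equations and initial reduction}\label{s4}

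\subsection{The averaged equation}
For an irreducible unitary representation $\pi$ of $G$, let $|\pi|^2$ be one plus its nonnegative Casimir eigenvalue. The next lemma is a weak form of an estimate of Dolgopyat \cite{Dol}. We recall the Solovay--Kitaev argument \cite{DN} behind it, because we need uniformity in the tuple.

\begin{Lem}\label{coh}
There are an integer $\varrho=\varrho(G)\geq1$ and a neighborhood $\cU\subset G^m$ of the initial tuple such that the following holds, uniformly for $(R_i)\in\cU$.
\begin{enumerate}
\item[(a)] The $R_i$ generate a dense subgroup. For every nontrivial irreducible $\pi$,
\[\Big\|\Big(1-\sum p_i\pi(R_i^{\pm1})\Big)^{-1}\Big\|\leq C|\pi|.\]
\item[(b)] Let $\psi$ be a smooth function or vector field on a compact $G$-manifold. There is $w$ with
\[w-\sum p_iR_i^*w=\psi-[\psi],\qquad \|w\|_r\leq C\|\psi\|_{r+\varrho}.\]
It is obtained by applying to $\gamma\mapsto\gamma^*\psi$ a distribution $\kappa$ on $G$, independent of $\psi$ and bounded on $C^\varrho(G)$.
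\end{enumerate}
\end{Lem}
\begin{proof}
Let $n=\dim G$. Since $\fg=[\fg,\fg]$, an element within $\delta$ of $e$ is within $C\delta^{3/2}$ of a product of $n$ commutators of elements within $C\delta^{1/2}$ of $e$. Moving these elements by $\delta$ changes the product by $O(\delta^{3/2})$. So if the words of length at most $L$ are $\delta$-dense, those of length at most $(4n+1)L$ are $C\delta^{3/2}$-dense. The recursion starts from one finite density condition, which is open. Thus, on some $\cU$, the words of length at most $C\delta^{-1/2}$ are $\delta$-dense for all $\delta<1$.

Let $v$ be a unit vector of $\pi$. The average of $\pi(\gamma)v$ is zero, so some $\gamma$ moves $v$ by at least $1$. The map $\gamma\mapsto\pi(\gamma)v$ is $|\pi|$-Lipschitz. Taking $\delta=1/(2|\pi|)$, we find a generator that moves $v$ by at least $|\pi|^{-1/2}/C$. Now (a) follows from
\[\operatorname{Re}\Big\langle v-\sum p_i\pi(R_i^{\pm1})v,v\Big\rangle=\tfrac12\sum p_i\|\pi(R_i)v-v\|^2.\]

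For (b), let $\kappa$ be the distribution whose Fourier coefficients are these inverses, and zero at the trivial representation. It inverts convolution with $\delta_e-\sum p_i\delta_{R_i}$ modulo Haar measure. By (a) it is bounded on $C^\varrho(G)$ for an even $\varrho$ with $\sum_\pi(\dim\pi)^2|\pi|^{1-\varrho}<\infty$.
\end{proof}

\subsection{The obstruction}
Consider a tuple
\begin{equation}\label{form}
f_i=R_i\circ e(Y_i),\qquad (R_i)\in\cU,\qquad \eta=\|Y\|_\ell,
\end{equation}
where $\ell\geq\varrho+2$ will be fixed later. To first order, conjugation by $e(W)$ replaces $Y_i$ by
\begin{equation}\label{Z}
Z_i=Y_i+W-R_i^*W.
\end{equation}
In general no $W$ removes all the $Y_i$. But every vector field has zero average, by Lemma \ref{prim}. Hence Lemma \ref{coh} provides $W$ with
\begin{equation}\label{W}
\sum p_iZ_i=0,\qquad \|W\|_r\leq C\|Y\|_{r+\varrho}.
\end{equation}
We call $(Z_i)$ the \emph{obstruction}. Its part in $\fg$ can be absorbed into the $R_i$. We say that the obstruction is \emph{$c$-small} if
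\[\dist_{C^0}(Z_i,\fg)\leq\eta^{1+c}\qquad\text{for all }i.\]

Theorems \ref{A} and \ref{D} reduce to the following three statements.

\begin{The}\label{alt}
Given $\ell\geq\varrho+2$ and $0<c\leq1$, there is $k=k(\varrho,\ell,c)$ with the following property. For any $\eta_0>0$, every tuple sufficiently $C^k$-close to the initial one is smoothly conjugate either to a tuple in $\cU$, or to a tuple \eqref{form} with $0<\eta\leq\eta_0$ whose obstruction is not $c$-small.
\end{The}

\begin{Pro}\label{key}
There are $\ell$ and $c$, depending only on $(G,K)$, such that the following holds for small $\eta>0$. If a tuple \eqref{form} has an ergodic stationary measure $\mu$ with $\lambda_d(\mu)\geq-\eta^3$, then its obstruction is $c$-small.
\end{Pro}

\begin{Pro}\label{erg}
Let $K^\circ$ act irreducibly on $\fm$. There are $\ell$ and $c$, depending only on $(G,K)$, such that the following holds for small $\eta>0$. If the maps \eqref{form} preserve a common smooth positive density and their obstruction is not $c$-small, then they generate an ergodic action.
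\end{Pro}

\begin{proof}[Proof of Theorems \ref{A} and \ref{D}]
Apply Theorem \ref{alt} with the constants of Proposition \ref{key}. Its first alternative is (i). Smooth conjugacies preserve exponents, so its second alternative gives (ii) with $\chi=\eta^3$. Clearly (i) excludes (ii).

For Theorem \ref{D}, use equal weights and the constants of Proposition \ref{erg}. In the first alternative the action is ergodic because a tuple in $\cU$ generates a dense subgroup. In the second it is ergodic by Proposition \ref{erg}.
\end{proof}

The maps \eqref{form}, the obstruction and invariant densities lift to $G/K^\circ$. An ergodic stationary measure has an ergodic stationary lift with the same exponents. Therefore, \emph{in the proofs of Propositions \ref{key} and \ref{erg} we may and do assume that $K$ is connected}. Both proofs use the following coordinates. Denote by $\phi_U$ the time-one map of a vector field $U$.

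\begin{Lem}\label{nf}
Let $\ell'=\ell-\varrho-5\geq1$ and let $\eta$ be small. Then
\[\tilde f_i:=e(W)^{-1}f_i\,e(W)=R_i\circ\phi_{U_i}\circ e(T_i),\qquad \|U_i-Z_i\|_{\ell'}\leq C\eta^2,\quad\|T_i\|_{\ell'}\leq C\eta^3.\]
In particular $\bar U=\sum p_iU_i$ satisfies $\|\bar U\|_{\ell'}\leq C\eta^2$.
\end{Lem}
\begin{proof}
By \eqref{comp}, $\tilde f_i=R_i\circ e(\tilde Y_i)$ with $\tilde Y_i=Z_i+O(\eta^2)$ in $C^{\ell-\varrho-1}$. Put $U_i=\tilde Y_i-\frac12\nabla_{\tilde Y_i}\tilde Y_i$. In a chart with Christoffel symbols $\Gamma$, both $e(\tilde Y_i)$ and $\phi_{U_i}$ equal
\[x+\tilde Y_i-\tfrac12\Gamma(\tilde Y_i,\tilde Y_i)+O(\eta^3)\]
in $C^{\ell'+1}$. The last assertion follows from \eqref{W}.
\end{proof}

\section{The obstruction and the Lyapunov exponents}\label{s5}

Put $V_i=Z_i/\eta$, so that $\|V_i\|_{\ell-\varrho}\leq C$. We assume $\ell'\geq\varrho+3$. An orthonormal basis identifies $\fm$ with $\RR^d$ and $K$ with a subgroup of $\mathrm{SO}(d)$. Matrices carry the Hilbert--Schmidt norm.

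Let $\Sigma$ be the compact set of $K$-invariant positive semidefinite symmetric matrices of trace $1$. Each $\sigma\in\Sigma$ defines an invariant quadratic form on $T^*M$, possibly degenerate, which we also denote by $\sigma$.

\subsection{The averaged operator}
Given a vector field $V$, let $v\in\fm\subset\fg$ be the element with the same value at $o$. The field $V-v$ vanishes at $o$, and we denote its derivative there by $X_V$. Since $v$ preserves all invariant tensors, at $o$ we have
\begin{equation}\label{lie}
\dv V=\tr X_V,\qquad L_Vg_0=X_V+X_V^T,\qquad L_V\sigma=-(X_V\sigma+\sigma X_V^T).
\end{equation}
Choose $i$ according to the weights and $\gamma\in G$ according to Haar measure. This gives random matrices
\[X=X_{\gamma^*V_i},\qquad S=\tfrac12(X+X^T).\]
Their laws are invariant under conjugation by $K$. Expectations of squares of the quantities in \eqref{lie} are weighted sums of squared $L^2$ norms. For example, $\EE(\tr X)^2=\sum p_i\|\dv V_i\|_{L^2}^2$.

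Diffeomorphisms and vector fields lift to the frame bundle, and we denote the lifts by the same letters. A $G$-invariant function $b$ on the frame bundle is the same as a left $K$-invariant function on $\mathrm{GL}(d)$. A matrix $X$ acts on such a function by $Xb(u)=\frac d{dt}\big|_0b(e^{tX}u)$.

\begin{Lem}\label{gen}
For every smooth invariant $b$,
\[\sum p_i[V_i^2b]=\cL b:=\EE\big(X^2b-(\tr X)\,Xb\big).\]
\end{Lem}
\begin{proof}
Fix $V=V_i$. Let $v(\gamma)\in\fm$ be the value of $\gamma^*V$ at $o$, and let $X(\gamma)=X_{\gamma^*V}$. The vector field $\tilde v(\gamma)=\gamma\cdot v(\gamma)$ on $G$ is right $K$-invariant and projects to $V$. So its divergence is $\tr X(\gamma)$.

The field $(\tilde v(\gamma),X(\gamma)u)$ on $G\times\mathrm{GL}(d)$ projects to the lift of $V$ under $(\gamma,u)\mapsto\gamma_*u$. Since $b$ does not depend on $\gamma$,
\[Vb=X(\gamma)b,\qquad V^2b=X(\gamma)^2b+(\tilde vX)(\gamma)\,b.\]
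Integration by parts gives $\int\tilde vX\,d\gamma=-\int(\tr X)X\,d\gamma$, and the lemma follows.
\end{proof}

Let $\cF$ be the bundle of complete flags in $TM$. For a frame $u=(u_1,\dots,u_d)$ put $b_j(u)=\log\|u_1\wedge\dots\wedge u_j\|$. We call a function \emph{admissible} if it has the form
\[b=\sum_{j=1}^dt_jb_j+\varphi,\]
where $t_j\in\RR$ and $\varphi$ is a smooth invariant function of the flag. We set $|b|_r=\sum|t_j|+\|\varphi\|_r$. For a diffeomorphism $h$ and a vector field $V$, the functions $b\circ h-b$ and $Vb$ depend only on the flag.

\begin{Lem}\label{exp}
Let $\nu$ be a stationary probability measure on $\cF$ for the $\tilde f_i$, and let $\Lambda_j=\sum_ip_i\int(b_j\circ\tilde f_i-b_j)\,d\nu$. For every admissible $b$,
\begin{equation}\label{expan}
\Big|\sum t_j\Lambda_j-\frac{\eta^2}2\int\cL b\,d\nu\Big|\leq C\eta^3|b|_{\varrho+3}.
\end{equation}
In particular,
\begin{equation}\label{sum}
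\Lambda_d=-\frac{\eta^2}2\EE(\tr X)^2+O(\eta^3).
\end{equation}
\end{Lem}
\begin{proof}
Let $\psi$ be a smooth function on $\cF$, and take $w$ from Lemma \ref{coh}(b). By stationarity,
\begin{equation}\label{avg}
\Big|\int(\psi-[\psi])\,d\nu\Big|=\Big|\sum p_i\int(w\circ\tilde f_i-w\circ R_i)\,d\nu\Big|\leq C\eta\|\psi\|_{\varrho+1}.
\end{equation}
Since $b\circ R_i=b$, Lemma \ref{nf} and Taylor's formula give
\[\sum p_i(b\circ\tilde f_i-b)=\bar Ub+\frac{\eta^2}2\sum p_iV_i^2b+O(\eta^3|b|_3).\]
The left side has integral $\sum t_j\Lambda_j$. Apply \eqref{avg} to the first two terms on the right. The first has size $O(\eta^2)$ and average $[\bar Ub]=[\bar U]b=0$. The average of the second is given by Lemma \ref{gen}. This proves \eqref{expan}. For \eqref{sum}, note that $Xb_d=\tr X$ and $X^2b_d=0$.
\end{proof}

We need an explicit formula for $X^2b_j$. Let $P_j$ be the orthogonal projection onto the $j$-th subspace of a flag. Write
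\[e^{tX^T}e^{tX}=1+2tS+t^2\big(2S^2-\tfrac12[X,X^T]\big)+O(t^3).\]
Expanding half the logarithm of the determinant of this form on that subspace, we get
\begin{equation}\label{hess}
Xb_j=\tr(P_jS),\qquad X^2b_j=-\tfrac12\tr\big(P_j[X,X^T]\big)+2\|(1-P_j)SP_j\|^2.
\end{equation}
The last term is nonnegative. We now change the metric so that the commutator term becomes small on average.

\subsection{A balanced metric}
In this subsection $X$ is any random matrix with $K$-invariant law and $\EE\|X\|^2\leq1$. The second moments $\EE(X\otimes X)$ of such matrices form a compact semialgebraic set $\mathcal C$, namely the invariant positive semidefinite forms of trace at most $1$.

\begin{Lem}\label{bal}
There is $C_1$ such that for every small $\delta>0$ and every such $X$ there is $a\in\mathrm{GL}(d)$, commuting with $K$, for which $X'=aXa^{-1}$ satisfies
\[\EE\|X'\|^2\leq1,\qquad\big\|\EE[X',X'^T]\big\|\leq\delta,\qquad\|a\|+\|a^{-1}\|\leq\delta^{-C_1}.\]
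\end{Lem}
\begin{proof}
Solve $\dot a=-\EE[X',X'^T]\,a$ with $a(0)=1$. The solution commutes with $K$, and
\[\frac d{dt}\EE\|X'\|^2=-2\big\|\EE[X',X'^T]\big\|^2.\]
So the first two inequalities hold at some time $t\leq\delta^{-2}$. At that time $\|a^{\pm1}\|\leq Ce^{2/\delta^2}$.

Consider the infimum of $\|a\|+\|a^{-1}\|$ over all $a$ commuting with $K$ and satisfying the first two inequalities, and take its supremum over $\mathcal C$. We have just seen that this function of $\delta$ is finite. It is semialgebraic by the Tarski--Seidenberg theorem, so it grows at most polynomially.
\end{proof}

\begin{Lem}\label{conf}
Given $r\geq1$, there are $c_1,C>0$ with the following property. Let $0<\vep<1$, and let $\nu_0$ be a probability measure on the flags of $\RR^d$ such that
\begin{equation}\label{hyp}
\Big|\int\EE X^2b\,d\nu_0\Big|\leq\vep|b|_r\qquad\text{for all admissible }b.
\end{equation}
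Then there is $\sigma\in\Sigma$ with $\EE\dist(X\sigma+\sigma X^T,\RR\sigma)^2\leq C\vep^{c_1}$.
\end{Lem}
\begin{proof}
We may assume that $\vep$ is small. Take $a$ from Lemma \ref{bal}. If $b$ is admissible, then so is $b(a\,\cdot)$, and its norm is at most $\delta^{-C_2}|b|_r$ with $C_2=C_2(K,r)$. Choose $\delta=\vep^{1/(C_2+1)}$. Then $X'$ and $\nu'=a_*\nu_0$ satisfy \eqref{hyp} with $\delta$ in place of $\vep$. Let $S'$ be the symmetric part of $X'$.

\smallskip
\emph{Step 1: most flags almost diagonalize $S'$.}
Given a flag, use an orthonormal basis adapted to it, and denote by $\diag$ and $\off$ the diagonal and off-diagonal parts of a matrix. The function
\[D=\EE\|\off S'\|^2\]
of the flag is $K$-invariant, and $|D|_r\leq C$. We have $2\sum_j\|(1-P_j)S'P_j\|^2\geq\|\off S'\|^2$. So \eqref{hess} and \eqref{hyp}, with $b=\sum b_j$, give
\begin{equation}\label{Dsmall}
\int D\,d\nu'\leq C\delta.
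\end{equation}

\emph{Step 2: $X'$ almost commutes with an independent copy $S_1$ of $S'$.}
We use $D$ itself as a test function. Fix a flag and an adapted basis. Let $\Omega$ be the skew matrix with the same strictly lower triangular part as $X'$. Under $e^{tX'}$, the adapted orthonormal basis moves by $1+t\Omega+O(t^2\|X'\|^2)$. Differentiating $D$ twice and using the Cauchy--Schwarz inequality, we obtain
\[\EE X'^2D=2\,\EE\|\off[S_1,\Omega]\|^2+O(\sqrt D).\]
Next, $X'=\Omega+\diag S'+O(\|\off S'\|)$, and $[\diag S_1,\Omega]$ has zero diagonal. Hence
\[[S_1,X']=\off[S_1,\Omega]+O\big(\|\off S_1\|\,\|X'\|+\|S_1\|\,\|\off S'\|\big).\]
By independence, at every flag
\[\EE\|[S_1,X']\|^2\leq\EE X'^2D+C\sqrt D.\]
The left side does not depend on the flag. Integrate against $\nu'$, and use \eqref{hyp} and \eqref{Dsmall}. This gives
\begin{equation}\label{comm}
\EE\|[S_1,X']\|^2\leq C\delta^{1/2}.
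\end{equation}

\emph{Step 3: $X'$ is almost conformal on the blocks of a splitting.}
Consider the tuples $(Q_1,\dots,Q_d)$ of orthogonal projections, possibly zero, that commute with $K$ and have sum $1$. They form a compact algebraic set. Let
\[F_1=\EE\|[S_1,X']\|^2,\qquad F_2=\min_{(Q_j)}\sum_j\EE\dist(X'Q_j+Q_jX'^T,\RR Q_j)^2.\]
These are continuous semialgebraic functions of the second moment of $X'$ in $\mathcal C$.

Suppose that $F_1=0$, and let $\mathfrak a$ be the linear span of the support of $X'$. The symmetric parts of the elements of $\mathfrak a$ commute with $\mathfrak a$ and with its transpose, hence with each other. Their joint eigenspaces are permuted by $K$. Since $K$ is connected, each of them is invariant. The corresponding projections $Q_j$ commute with $X'$, and $X'Q_j+Q_jX'^T=2S'Q_j\in\RR Q_j$. Thus $F_2=0$.

The \L ojasiewicz inequality and \eqref{comm} now give $F_2\leq C\delta^{c_2}$ for some $c_2>0$.

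\smallskip
\emph{Step 4: return to the original metric.}
Take a minimizing tuple $(Q_j)$, and put $\sigma_j=a^{-1}Q_j(a^{-1})^T$. The traces of the $\sigma_j$ add up to $\|a^{-1}\|^2$. Choose $j$ with $\tr\sigma_j\geq\|a^{-1}\|^2/d$. Since
\[X\sigma_j+\sigma_jX^T=a^{-1}(X'Q_j+Q_jX'^T)(a^{-1})^T,\]
the matrix $\sigma=\sigma_j/\tr\sigma_j$ satisfies $\EE\dist(X\sigma+\sigma X^T,\RR\sigma)^2\leq d^2F_2$. The size of $a$ has cancelled, and the lemma follows.
\end{proof}

\section{Almost conformal vector fields}\label{s6}

The form $\sigma$ depends on the perturbation, and its rank is not known. So all estimates in this section must be uniform in $\sigma\in\Sigma$.

Take an orthonormal eigenbasis of $\sigma$, with eigenvalues $s_a^2$ and $s_1\geq\dots\geq s_d\geq0$. A fixed local section of $G\to M$ extends it to a frame $e_1,\dots,e_d$ near $o$. There
\[\sigma=\sum E_a\otimes E_a,\qquad E_a=s_ae_a.\]
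For $I=(a_1,\dots,a_k)$ put $|I|=k$ and $E_I=[E_{a_1},[\dots,E_{a_k}]\dots]$. By Lemma \ref{prim}, the vectors $E_I(o)$ with $|I|\leq d$ span $T_oM$. By compactness, the matrix with these columns has a right inverse bounded independently of $\sigma$ and of the eigenbasis.

\subsection{The conformal factor}

\begin{Lem}\label{popp}
Let $\|V\|_{d+2}+\|\omega\|_{d+1}\leq C$, where $\omega$ is a function. Let $0<\delta<1$, and suppose that
\[\|L_V\sigma+2\omega\sigma\|_d+\|\dv V\|_0\leq\delta.\]
Then $\|\omega\|_0\leq C\delta^{1/(2d+2)}$.
\end{Lem}
\begin{proof}
By homogeneity it suffices to bound $\omega(o)$. Subtracting an element of $\fg$, we may assume that $V(o)=0$. Write $[V,e_b]=-\sum_ax_{ab}e_a$. The hypothesis says that
\[r_{ab}:=x_{ab}s_b^2+x_{ba}s_a^2-2\omega s_a^2\delta_{ab}=O(\delta)\quad\text{in }C^d,\]
where $\delta_{ab}$ is the Kronecker symbol. Define a skew matrix function $A$ by $A_{ab}=x_{ab}s_b/s_a$ for $a<b$, with the value $0$ if $s_a=0$. It is bounded in $C^d$. Consider
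\[x_{ab}s_b-s_a(\omega\delta_{ab}+A_{ab}).\]
This vanishes for $a<b$. For $a\geq b$ it is $O(s_b)$. If $s_b\neq 0$, it also equals $r_{ab}/s_b$ for $a>b$ and $r_{bb}/(2s_b)$ for $a=b$. So it is always $O(\sqrt\delta)$ in $C^d$. Therefore
\[[V,E_b]=-\omega E_b-\sum_aA_{ab}E_a+O(\sqrt\delta).\]

Now apply the Jacobi identity and the Leibniz rule, by induction on $|I|\leq d$. We get
\[[V,E_I]=-|I|\,\omega E_I-\sum_{|J|=|I|}\mathbf A_{JI}E_J+\sum_{|J|<|I|}c_{JI}E_J+O(\sqrt\delta).\]
Here the $c_{JI}$ are bounded, and $\mathbf A$ is the skew matrix induced by $A$ on tensor powers.

Let $0<t<1$. Let $\mathbf E$ be the matrix with columns $t^{|I|}E_I(o)$, and let $\mathbf D$ be the diagonal matrix with entries $|I|$. Since $[V,E_I](o)=-X_VE_I(o)$, we have
\[X_V\mathbf E=\mathbf E\big(\omega(o)\mathbf D+\mathbf A+O(t)\big)+O(\sqrt\delta).\]
The pseudo-inverse $\mathbf E^+$ has norm $O(t^{-d})$, and $\Pi=\mathbf E^+\mathbf E$ is an orthogonal projection of rank $d$. Multiply by $\mathbf E^+$ and take traces. As $\tr(\Pi\mathbf A)=0$, we find
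\[\tr X_V=\omega(o)\tr(\Pi\mathbf D)+O\big(t+t^{-d}\sqrt\delta\big).\]
We have $\tr(\Pi\mathbf D)\geq d$ and $|\tr X_V|\leq\delta$. It remains to take $t=\delta^{1/(2d+2)}$.
\end{proof}

\subsection{From sub-Riemannian to Riemannian isometries}

\begin{Lem}\label{kill}
Let $\|V\|_2\leq C$ and $\|L_V\sigma\|_1+\|\dv V\|_1\leq\delta<1$. Then $\dist_{L^2}(V,\fg)\leq C\delta^{1/2}$.
\end{Lem}
\begin{proof}
Let $\Delta$ be the nonnegative Laplacian of $g_0$, which is the Casimir operator. The operator $\Delta_\sigma\psi=-\dv(\sigma\,d\psi)$ is symmetric and $G$-invariant. So it preserves the finite-dimensional eigenspaces of $\Delta$. H\"ormander's subelliptic estimate \cite[\S22.2]{Hor} gives $\tau>0$ with
\[\|\psi\|_{H^\tau}^2\leq C\big(\langle\Delta_\sigma\psi,\psi\rangle+\|\psi\|_{L^2}^2\big).\]
The constants depend only on bounds for finitely many derivatives of the $E_a$ and on the spanning bound stated above. They are therefore uniform in $\sigma$.

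Fix a finite sum $\cH_0$ of eigenspaces of $\Delta$ whose differentials span $T^*M$ everywhere. Let $\lambda_0$ bound all the $\Delta_\sigma$ on $\cH_0$. By the subelliptic estimate, a fixed finite sum $\cH_1$ of eigenspaces of $\Delta$ contains all eigenfunctions of all $\Delta_\sigma$ with eigenvalue at most $\lambda_0+1$. So the spectrum of $\Delta_\sigma$ has a gap of length at least $1/(1+\dim\cH_1)$ in $[\lambda_0,\lambda_0+1]$.

Let $\cH$ be the spectral subspace below this gap, and let $(\psi_j)$ be a real orthonormal eigenbasis of $\cH$. The space $\cH$ is $G$-invariant and $\cH_0\subset\cH\subset\cH_1$. Hence
\[g=\sum d\psi_j^2\]
is an invariant Riemannian metric, and it lies in a fixed compact set of such metrics.

A direct computation gives
\[[\Delta_\sigma,V]\psi=\dv\big((L_V\sigma)\,d\psi\big)+\sigma(d\dv V,d\psi).\]
If $\lambda$ is the eigenvalue of $\psi_j$, it follows that $\|(\Delta_\sigma-\lambda)V\psi_j\|_{L^2}\leq C\delta$. Because of the gap,
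\[V\psi_j=\sum_ka_{jk}\psi_k+\rho_j,\qquad\rho_j\perp\cH,\qquad\|\rho_j\|_{L^2}\leq C\delta.\]
The $\rho_j$ are bounded in $H^2$, so $\|\rho_j\|_{H^1}\leq C\delta^{1/2}$. Also $a_{jk}+a_{kj}=-\int\psi_j\psi_k\dv V=O(\delta)$. Therefore
\[L_Vg=\sum_{j,k}(a_{jk}+a_{kj})\,d\psi_j\,d\psi_k+2\sum_jd\rho_j\,d\psi_j=O(\delta^{1/2})\quad\text{in }L^2.\]
We conclude by \eqref{korn}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Take $\ell=2\varrho+d+8$. Transport $\mu$ to the conjugate tuple $(\tilde f_i)$, and choose a stationary lift $\nu$ to $\cF$. The Birkhoff sums of $b_j\circ\tilde f_i-b_j$ are logarithms of Jacobians on $j$-planes. Hence
\[j\lambda_d(\mu)\leq\Lambda_j\leq j\lambda_1(\mu),\qquad\Lambda_d=\lambda_1(\mu)+\dots+\lambda_d(\mu).\]
Since $\lambda_d(\mu)\geq-\eta^3$, formula \eqref{sum} gives
\begin{equation}\label{div}
\EE(\tr X)^2\leq C\eta
\end{equation}
and $\Lambda_d\leq C\eta^3$. It follows that $\lambda_1(\mu)\leq C\eta^3$, so all the $\Lambda_j$ are $O(\eta^3)$.

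On invariant functions, $\nu$ agrees with a $K$-invariant probability measure $\nu_0$ on the flags at $o$. By \eqref{div}, the first order part of $\cL b$ is $O(\eta^{1/2}|b|_1)$. Thus \eqref{expan} gives
\[\Big|\int\EE X^2b\,d\nu_0\Big|\leq C\eta^{1/2}|b|_{\varrho+3}.\]
Apply Lemma \ref{conf} to a fixed multiple of $X$. We obtain $\sigma\in\Sigma$ such that, for every $i$,
\[\|L_{V_i}\sigma+2\omega_i\sigma\|_{L^2}+\|\dv V_i\|_{L^2}\leq C\eta^{c_3},\qquad\omega_i=-\frac{\langle L_{V_i}\sigma,\sigma\rangle}{2\|\sigma\|^2}.\]
Here and below the $c_j>0$ depend only on $(G,K)$.

The $V_i$ are bounded in $C^{d+2}$. By \eqref{interp} the same quantities are $O(\eta^{c_4})$ in $C^d$. Lemma \ref{popp} and \eqref{interp} then give
\[\|L_{V_i}\sigma\|_1+\|\dv V_i\|_1\leq C\eta^{c_5}.\]
Lemma \ref{kill} and \eqref{interp} give $\dist_{C^0}(V_i,\fg)\leq C\eta^{c_6}$. Since $Z_i=\eta V_i$, the obstruction is $c$-small with $c=\min(1,c_6/2)$, once $\eta$ is small. \qed

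\section{Inductive lemma and the KAM iterative scheme}\label{s7}

In this section we prove Theorem \ref{alt}. The group $K$ need not be connected.

\begin{Lem}\label{step}
Consider a tuple \eqref{form} with $\eta$ small and with $c$-small obstruction. For $N\geq1$ put $W_N=\mathrm S_NW$ and $H=e(W_N)$. There are $\xi_i\in\fg$ with $|\xi_i|\leq C\eta$ such that
\[H^{-1}\circ f_i\circ H=R_i\exp(\xi_i)\circ e(Y_i'),\]
and for every $r\geq\ell$,
\begin{equation}\label{stepest}
\|Y'\|_0\leq C_r\big(\eta^{1+c}+N^{\varrho-r}\|Y\|_r\big),\qquad\|Y'\|_r\leq C_rN^\varrho\|Y\|_r.
\end{equation}
Moreover $\|W_N\|_r\leq C_r\|Y\|_{r+\varrho}$ for every $r\geq0$.
\end{Lem}
\begin{proof}
The last assertion follows from \eqref{smooth} and \eqref{W}. For $r\geq\ell$ these inequalities also give
\[\|W_N\|_r\leq C_rN^\varrho\|Y\|_r,\qquad\|W-W_N\|_0\leq C_rN^{\varrho-r}\|Y\|_r.\]
Choose $\xi_i$ with $\|Z_i-\xi_i\|_0\leq\eta^{1+c}$. Then $|\xi_i|\leq C\eta$, and
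\[e(Y_i')=\exp(-\xi_i)\circ e(R_i^*W_N)^{-1}\circ e(Y_i)\circ e(W_N).\]
All four factors are $O(\eta)$-close to the identity in $C^1$. The first inequality of \eqref{comp} gives the bound on $\|Y'\|_r$. The second gives, in $C^0$,
\[Y_i'=(Z_i-\xi_i)+(W_N-W)-R_i^*(W_N-W)+O(\eta^2).\]
This proves the bound on $\|Y'\|_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alt}]
Set $\beta=c/4$. Choose an integer $k\geq4\ell/\beta$ with $(k-\varrho)\beta\geq6\varrho$. For small $\vep_0$ put
\[\vep_j=\vep_0^{(1+\beta)^j},\qquad N_j=\vep_j^{-\beta/(2\varrho)}.\]
Start with $\|Y^{(0)}\|_k\leq\vep_0$. We construct conjugate tuples $R_i^{(j)}\circ e(Y_i^{(j)})$, with $R^{(j)}\in\cU$, such that
\begin{equation}\label{ind}
\|Y^{(j)}\|_0\leq\vep_j,\qquad\|Y^{(j)}\|_k\leq\vep_j^{-1}.
\end{equation}

Suppose that \eqref{ind} holds at step $j$. By \eqref{interp},
\[\eta_{(j)}:=\|Y^{(j)}\|_\ell\leq C\vep_j^{1-2\ell/k}\leq\vep_j^{1-\beta}\leq\eta_0.\]
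If $\eta_{(j)}=0$, the first alternative holds. If $\eta_{(j)}>0$ and the obstruction is not $c$-small, the second holds. Otherwise we apply Lemma \ref{step} with $N=N_j$ and $r=k$. Since $(1-\beta)(1+4\beta)\geq1+2\beta$, we get
\[\|Y^{(j+1)}\|_0\leq C\big(\vep_j^{1+2\beta}+\vep_j^2\big)\leq\vep_{j+1},\qquad\|Y^{(j+1)}\|_k\leq C\vep_j^{-1-\beta/2}\leq\vep_{j+1}^{-1}.\]
The total displacement of the $R_i^{(j)}$ is at most $C\sum\vep_j^{1-\beta}$. For small $\vep_0$ they stay in a compact subset of $\cU$. This completes the induction.

Assume now that the process never stops. Then $R^{(j)}$ converges to some $R^{(\infty)}\in\cU$. For every $r\geq\ell$, \eqref{stepest} gives
\[\vep_{j+1}\|Y^{(j+1)}\|_r\leq C_r\,\vep_j^{\beta/2}\cdot\vep_j\|Y^{(j)}\|_r.\]
So the sequence $\vep_j\|Y^{(j)}\|_r$ is bounded. Interpolating between $C^0$ and $C^r$ with $r\geq4s$, we get $\|Y^{(j)}\|_s\leq C_s\vep_j^{1/2}$ for every $s$.

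The conjugacy $H^{(j)}$ of step $j$ is therefore $O(\vep_j^{1/2})$-close to the identity in every $C^s$ norm. It follows that $H^{(0)}\circ\dots\circ H^{(j)}$ converges in $C^\infty$. The limit $H$ is $C^1$-close to the identity, so it is a diffeomorphism. It satisfies $H^{-1}\circ f_i\circ H=R_i^{(\infty)}$.
\end{proof}

\section{Ergodicity}\label{s8}

It remains to prove Proposition \ref{erg}. Recall that $K$ is connected and acts irreducibly on $\fm$. We keep the notation of Section \ref{s5} and set
\[c=\frac1{4(d+2)}.\]
The estimates below involve finitely many derivatives of $U_i$ and $T_i$, their number depending only on $(G,K)$. We fix $\ell$ large enough for all of them.

Since the maps preserve a smooth density, their logarithmic Jacobian is a coboundary. So $\Lambda_d=0$, and \eqref{div} holds by \eqref{sum}. The obstruction is not $c$-small, so $\dist_{C^0}(V_i,\fg)>\eta^c$ for some $i$. By \eqref{interp} and \eqref{korn},
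\begin{equation}\label{big}
\EE\|S\|^2\geq\eta^{1/4}/C.
\end{equation}

\begin{Lem}\label{pos}
There is $c_*\in(0,1]$, depending only on $K$, with the following property. For every traceless symmetric random matrix $S^0$ with $K$-invariant law and finite second moment, and every orthogonal projection $P$ of rank one,
\[\EE\|(1-P)S^0P\|^2\geq c_*\,\EE\|S^0\|^2.\]
\end{Lem}
\begin{proof}
By compactness of the set of normalized second moments, it suffices to show that $S^0=0$ if the left side vanishes. In that case the span $\mathfrak s$ of the support of $S^0$ has a common eigenvector $v$. The vectors of $Kv$ are also common eigenvectors, and they span $\fm$. So $\mathfrak s$ is simultaneously diagonalizable. Its joint eigenspaces are invariant under the connected group $K$. By irreducibility $\mathfrak s$ consists of scalars, hence is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{erg}]
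Let $\psi\in L^2$ be invariant under the $\tilde f_i$, with $\int\psi=0$. We must show that $\psi=0$. Put $s=c_*/2$, and define the Sobolev norms by powers of $1+\Delta$. We write $h_*\psi=\psi\circ h^{-1}$.

\smallskip
\emph{Step 1: $\psi$ has almost no low frequencies.}
By invariance, $\psi-\sum p_i(R_i)_*\psi=\sum p_i\big((\tilde f_i)_*\psi-(R_i)_*\psi\big)$. The $H^{-s-1}$ norm of the right side is at most $C\eta\|\psi\|_{H^{-s}}$. Lemma \ref{coh}(a) gives $\|\psi\|_{H^{-s-2}}\leq C\eta\|\psi\|_{H^{-s}}$. By interpolation,
\begin{equation}\label{low}
\|\psi\|^2_{H^{-s-1/2}}\leq C\eta^{1/2}\|\psi\|^2_{H^{-s}}.
\end{equation}

\emph{Step 2: an averaged identity.}
Let $Q$ be a classical pseudodifferential operator of order $-2s$, with real principal symbol $q$. Write $Q(\psi)=\operatorname{Re}\langle Q\psi,\psi\rangle$. The group $G$ acts on these operators by conjugation, so that $(\gamma^*Q)(\psi)=Q(\gamma_*\psi)$. For a vector field $U$ put
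\[U\cdot Q=[U,Q]+(\dv U)\,Q.\]
This operator has order $-2s$ and principal symbol $Uq+(\dv U)q$, with $U$ lifted to $T^*M$. If an isotopy $h_t$ is generated by fields $U_t$, then
\begin{equation}\label{der}
\frac d{dt}Q\big((h_t)_*\psi\big)=(U_t\cdot Q)\big((h_t)_*\psi\big).
\end{equation}
We use the usual continuity statements of the calculus \cite[\S18.1]{Hor}. Each seminorm of $U\cdot Q$ is controlled by a finite norm of $U$ and finitely many seminorms of $Q$. Finitely many seminorms also control the norm of $Q:H^{-s}\to H^s$.

Apply the distribution $\kappa$ to $\gamma\mapsto\gamma^*Q$, whose derivatives are commutators with $\fg$. We obtain an operator $Q'$ of the same order, with controlled seminorms, such that $Q-[Q]=Q'-\sum p_iR_i^*Q'$. The invariance of $\psi$ and \eqref{der} then give the analogue of \eqref{avg}:
\begin{equation}\label{opavg}
Q(\psi)=[Q](\psi)+O\big(\eta\|\psi\|^2_{H^{-s}}\big).
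\end{equation}
The implied constant is bounded by a multiple of a seminorm of $Q$.

Let $Q_0=(1+\Delta)^{-s}$, which is $G$-invariant. By Lemma \ref{nf}, \eqref{der} and Taylor's formula,
\begin{align*}
0&=\sum p_iQ_0\big((\tilde f_i)_*\psi\big)-Q_0(\psi)\\
&=(\bar U\cdot Q_0)(\psi)+\frac{\eta^2}2\sum p_i(V_i\cdot V_i\cdot Q_0)(\psi)+O\big(\eta^3\|\psi\|^2_{H^{-s}}\big).
\end{align*}
We have $\bar U=O(\eta^2)$ and $[\bar U\cdot Q_0]=[\bar U]\cdot Q_0=0$. Thus \eqref{opavg} yields
\begin{equation}\label{Lzero}
\mathbf L(\psi)=O\big(\eta\|\psi\|^2_{H^{-s}}\big),\qquad\mathbf L:=\sum p_i[V_i\cdot V_i\cdot Q_0].
\end{equation}

\emph{Step 3: $\mathbf L$ is negative at high frequencies.}
Let $q=|\zeta|^{-2s}$ be the principal symbol of $Q_0$, where $\zeta\in T^*M$. The principal symbol of $V\cdot V\cdot Q_0$ is
\[V^2q+2(\dv V)\,Vq+\big(V(\dv V)+(\dv V)^2\big)q.\]
The last bracket has zero average. By Lemma \ref{gen} and \eqref{div}, the principal symbol of $\mathbf L$ at a unit covector $\zeta$ is therefore
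\[\EE\,\frac{d^2}{dt^2}\Big|_0\big|e^{-tX^T}\zeta\big|^{-2s}+O(\eta^{1/2}).\]
The matrix $\EE[X,X^T]$ is symmetric, invariant and traceless, so it vanishes by irreducibility. Let $P$ be the projection onto $\RR\zeta$. By \eqref{hess}, applied to $-X^T$ with $j=1$, the expectation above equals
\[-4s\,\EE\|(1-P)SP\|^2+4s^2\,\EE\langle S\zeta,\zeta\rangle^2.\]
Apply Lemma \ref{pos} to the traceless part of $S$, and use \eqref{div} again. Since $s=c_*/2$, the symbol is at most
\[-c_*^2\,\EE\|S\|^2+C\eta^{1/2}.\]

The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Hor} states that an operator of order $-2s$ with nonpositive principal symbol satisfies $Q(\psi)\leq C\|\psi\|^2_{H^{-s-1/2}}$. The constant is controlled by finitely many seminorms. It gives
\[\mathbf L(\psi)\leq\big(-c_*^2\,\EE\|S\|^2+C\eta^{1/2}\big)\|\psi\|^2_{H^{-s}}+C\|\psi\|^2_{H^{-s-1/2}}.\]
Combining this with \eqref{big}, \eqref{low} and \eqref{Lzero}, we obtain
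\[\eta^{1/4}\|\psi\|^2_{H^{-s}}\leq C\eta^{1/2}\|\psi\|^2_{H^{-s}}.\]
For small $\eta$ this forces $\psi=0$.
\end{proof}

\end{document}
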